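\documentclass[reqno,12pt]{article}

\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}

\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}
\newtheorem{coro}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calZ}{\mathcal{Z}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\trdeg}{\operatorname{trdeg}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{Algebraic relations between large zeros of Bessel functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\kappa\notin\Z+\frac12$ be a real algebraic number. We first prove that a variety of codimension at least $2$, defined over $\Qbar$, contains only finitely many points whose coordinates are distinct positive zeros of $J_\kappa$ of polynomially comparable sizes. We also bound from below the distance from such points to the variety. This gives finiteness in the Manin--Mumford problem for Bessel zeros on every curve over $\Qbar$ that does not lie in a special subvariety of dimension at most $2$, where only sparsity was known. We then prove that, apart from finitely many sets up to isometry, a set of orthogonal exponentials on the disc has at most $5$ elements. Fuglede's conjecture, which we do not prove, predicts at most $3$. Both results follow from a Schanuel-type inequality for large zeros, obtained by combining a form of Runge's method with the Ax--Schanuel theorem of Binyamini, Kiro, Kozma and Pila.
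\end{abstract}

\section{Introduction}

This paper deals with the algebraic relations that may hold between zeros of a Bessel function. We begin with the notation. Let $\kappa$ and $\tau$ be real algebraic numbers, with $\kappa\notin\Z+\frac12$. Let $\calZ$ be the set of positive zeros of
$$
\cos(\pi\tau)J_\kappa(x)+\sin(\pi\tau)Y_\kappa(x),
$$
where $J_\kappa$ and $Y_\kappa$ are the usual solutions of Bessel's equation $x^2y''+xy'+(x^2-\kappa^2)y=0$. The main case is $\tau=0$. The zeros of Airy's function are also covered, after the change of variable $x\mapsto\frac23|x|^{3/2}$.

When $\tau=0$ and $\kappa\in\Q$, the elements of $\calZ$ are transcendental by a theorem of Siegel~\cite{siegel}. They are expected to be algebraically independent, see \cite[\S 8]{bkkp}. To our knowledge, no two of them are known to be so. Our first result rules out any given pair of relations between large zeros of comparable sizes.

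\begin{theo}\label{theo:1}
Let $V\subset\C^n$ be an algebraic variety, defined over an extension of $\Q(\pi)$ of transcendence degree $t$, with $\dim V\le n-t-2$. For any $\delta\in(0,1)$ there exist $c,H_0>0$ such that
$$
\dist\big((z_1,\ldots,z_n),V\big)\ge H^{-c}
$$
whenever $H\ge H_0$ and $z_1,\ldots,z_n$ are pairwise distinct elements of $\calZ\cap[H^\delta,H]$.
\end{theo}

One may take $t=0$ if $V$ is defined over $\Qbar$. The theorem implies that $V$ contains only finitely many points with distinct coordinates in $\calZ$ and $\min z_j\ge(\max z_j)^\delta$.

Assume that $\kappa\ge0$ and $\tau=0$. Following Binyamini, Kiro, Kozma and Pila~\cite{bkkp}, a subvariety of $(\C^*)^n$ is called \emph{special} if it is defined by equations of the forms $x_j=\pm x_\ell$ and $x_j=\beta$, where $J_\kappa(\beta)=0$. The height of a special point is the largest modulus of its coordinates. These authors prove, for every real $\kappa\geq 0$ other than $1/2$, a weak form of the Manin--Mumford statement. For a non-special irreducible curve, it says that the number of special points of height at most $H$ is $O(H^\varepsilon)$. They point out that the usual passage from sparsity to finiteness is not available, because special points are not algebraic. Theorem~\ref{theo:1} provides a substitute.

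\begin{coro}\label{coro:1}
Let $\kappa\ge0$, $\tau=0$, and let $X\subset(\C^*)^n$ be an irreducible curve, defined over an extension of $\Q(\pi)$ of finite transcendence degree $t$.
\begin{enumerate}
\item[$(i)$] If $X$ is not contained in a special subvariety of dimension at most $t+2$, then $X$ has only finitely many special points.
\item[$(ii)$] If $X$ is not special, it has $o(\log\log H)$ special points of height at most $H$.
\end{enumerate}
\end{coro}

For instance, given positive algebraic numbers $\alpha,\beta$ such that $1,\alpha,\beta$ are distinct, the functions $J_0(x)$, $J_0(\alpha x)$ and $J_0(\beta x)$ have only finitely many common zeros.

\medskip

Our second result concerns a question of Fuglede. The functions $e^{2\ii\pi\lambda\cdot x}$, $\lambda\in\Lambda\subset\R^2$, are pairwise orthogonal on the unit disc if, and only if, $J_1(2\pi|\lambda-\lambda'|)=0$ for all $\lambda\ne\lambda'$ in $\Lambda$. We then say that $\Lambda$ is \emph{orthogonal}. Fuglede \cite{fug1,fug2} proved that such a set is finite, and conjectured that it has at most $3$ elements.

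\begin{theo}\label{theo:2}
\begin{enumerate}
\item[$(i)$] Up to isometry, there are only finitely many orthogonal sets with more than $5$ elements.
\item[$(ii)$] For any $\delta>0$ there are, up to isometry, only finitely many orthogonal sets with $5$ elements whose smallest distance is at least the $\delta$-th power of their diameter.
\end{enumerate}
\end{theo}

The earlier bounds grow with the size of the set. The number of points of an orthogonal set in $[-R,R]^2$ was shown to be $O(R^{2/3})$ by Iosevich and Kolountzakis~\cite{ik}, then $O(R^{3/5+\varepsilon})$ by Zakharov~\cite{zak}, and $O(R^\varepsilon)$ in \cite{bkkp}. Theorem~\ref{theo:2} replaces these bounds by $5$ as soon as the diameter exceeds an absolute constant.

\medskip

Both theorems are deduced from a Schanuel-type inequality (Proposition~\ref{prop:main}), whose proof runs as follows. A large zero $z$ satisfies $\varphi(z)\sim\pi m$, where $\varphi$ is a divergent series with algebraic coefficients and $m$ is an integer up to a fixed shift. Runge's method shows that if the zeros depend on $r$ formal parameters, then the numbers $m$ generate a field of transcendence degree at most $r$. On the other hand, $r$ parameters provide $r$ derivations, to which functional transcendence applies. The use of the phase $\varphi$ to label zeros by integers is taken from \cite{bkkp}, and so is the Ax--Schanuel theorem we need. The counting argument goes back to Runge~\cite{runge}. Wilkie~\cite{wilkie} used a related one to bound by $O(\log\log H)$ the number of integer points on transcendental curves that are analytic at infinity.

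The number $\pi$ costs one dimension in this argument, and we do not know how to recover it. As a result we prove neither finiteness for plane curves, nor Fuglede's conjecture: four points in the plane satisfy exactly one relation. Moreover our proofs do not provide the constants, nor the list of exceptions in Theorem~\ref{theo:2}. We leave aside the orders $\kappa\in\Z+\frac12$. Their zeros are governed by Schanuel's conjecture \cite[\S 8]{bkkp}, a proof of which has just been announced~\cite{oai}; we make no use of it.

\medskip

The paper is organized as follows. The inequality is stated and proved in Section~\ref{sec:2}. We derive Theorem~\ref{theo:1} and Corollary~\ref{coro:1} from it in Section~\ref{sec:3}, and Theorem~\ref{theo:2} in Section~\ref{sec:4}.

\section{A Schanuel-type inequality for large zeros}\label{sec:2}

\subsection{Statement of the inequality}\label{ssec:21}

Put $\K=\Q(\ii,\kappa,\tau)\subset\C$, and consider the formal series
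$$
a_\pm(x)=\sum_{k=0}^\infty\frac{(\frac12-\kappa)_k(\frac12+\kappa)_k}{k!\,(\pm2\ii x)^k},
\qquad
\varphi(x)=x+\frac1{2\ii}\log\frac{a_+(x)}{a_-(x)}=x+\frac{4\kappa^2-1}{8x}+\cdots.
$$
Their coefficients lie in $\K$, and $\varphi$ is odd. The expressions $x^{-1/2}e^{\pm\ii x}a_\pm(x)$ are independent formal solutions of Bessel's equation. By Hankel's expansion \cite[\S 7.2]{watson}, the argument of $J_\kappa(x)+\ii Y_\kappa(x)$ is asymptotic to $\varphi(x)-\kappa\pi/2-\pi/4$ as $x\to+\infty$. We may therefore attach to each $z\in\calZ$ a number $m(z)\in\Z+\tau+\frac\kappa2+\frac34$ in such a way that
\begin{equation}\label{eq:phase}
\pi\,m(z)\sim\varphi(z)\qquad(z\to+\infty,\ z\in\calZ),
\end{equation}
in the sense of asymptotic expansions to all orders. The gaps between consecutive elements of $\calZ$ tend to $\pi$.

We fix a non-principal ultrafilter on $\N$. All limits, estimates and comparisons between sequences are understood along this ultrafilter. Let $H=(H_\nu)$ be a real sequence tending to $+\infty$. A complex sequence $(x_\nu)$ is \emph{moderate} if $|x_\nu|\le H_\nu^C$ for some $C$, and \emph{negligible} if $|x_\nu|\le H_\nu^{-C}$ for every $C$. The moderate sequences modulo the negligible ones form a field $\calR$, introduced by Robinson~\cite{lr}. It carries the valuation
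$$
v(x)=-\lim\frac{\log|x_\nu|}{\log H_\nu},
$$
and it contains $\C$, on which $v$ is trivial. We write $\widehat\calR$ for its completion.

Let $\calF\subset\calR$ be the set of classes of sequences of elements of $\K$ whose (absolute, multiplicative) Weil height is moderate. It is a subfield of $\calR$. Liouville's inequality shows that if $x\in\calF$ is non-zero and represented by a sequence of height $O(H_\nu^C)$, then
\begin{equation}\label{eq:liouville}
v(x)\le[\K:\Q]\,C.
\end{equation}

\begin{prop}\label{prop:main}
Let $\delta>0$. For each $\nu$, let $z_{1,\nu},\ldots,z_{n,\nu}$ be pairwise distinct elements of $\calZ\cap[H_\nu^{\delta},H_\nu^{1/\delta}]$, and let $z_1,\ldots,z_n\in\calR$ be the classes of these sequences. Then
$$
\trdeg_{\calF}\calF(\pi,z_1,\ldots,z_n)\ge n .
$$
\end{prop}

Working over $\calF$ rather than $\Qbar$ allows relations whose coefficients grow with the zeros. This is needed for Theorem~\ref{theo:2}.

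\subsection{The Ax--Schanuel theorem for Bessel's equation}

The following statement is a special case of \cite[Theorem~1.4]{bkkp}. It extends a theorem of Ax~\cite{ax} on the exponential function.

\begin{prop}\label{prop:AS}
Let $(M,D)$ be a differential field with field of constants $\C$. Let $x_1,\ldots,x_n\in M\setminus\C$ satisfy $x_j\ne\pm x_\ell$ for $j\ne\ell$. For each $j$, let $W_j$ be a fundamental matrix, with entries in $M$, of Bessel's equation of order $\kappa\notin\Z+\frac12$ in the variable $x_j$. Let $t_1,\ldots,t_p\in M$ be $\Q$-linearly independent modulo $\C$, and let $e_1,\ldots,e_p\in M^*$ satisfy $De_j=e_jDt_j$. Then
$$
\trdeg_\C\C(t_1,\ldots,t_p,e_1,\ldots,e_p,x_1,\ldots,x_n,W_1,\ldots,W_n)\ge p+3n+1 .
$$
\end{prop}

\subsection{Proof of Proposition~\ref{prop:main}}

Let $m_j\in\calF$ be the class of the sequence $m(z_{j,\nu})$. Since $v(1/z_j)\ge\delta$, every series of $\K((1/x))$ converges in $\widehat\calR$ at $x=z_j$, and \eqref{eq:phase} becomes the equality
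\begin{equation}\label{eq:exact}
\varphi(z_j)=\pi m_j .
\end{equation}
We also have $z_j\ne\pm z_\ell$ for $j\ne\ell$, because distinct large zeros are at distance more than $1$ from each other.

Assume that the proposition is false. Then there is a subfield $F=\K(b_1,\ldots,b_s)$ of $\calF$, containing $m_1,\ldots,m_n$, such that
\begin{equation}\label{eq:assumption}
\trdeg_F F(\pi,z_1,\ldots,z_n)\le n-1 .
\end{equation}

\subsubsection{Construction of a local ring}

Put $y_j=1/z_j$ for $1\le j\le n$. Let $y_{n+1},\ldots,y_q$ be the products of $\pi,b_1,\ldots,b_s$ by a power of $y_1$, chosen so large that $v(y_j)\ge\delta$ for all $j\le q$. Evaluation at $(y_1,\ldots,y_q)$ defines a ring homomorphism $\K[[Y_1,\ldots,Y_q]]\to\widehat\calR$. Its image $B$ is a complete Noetherian local domain with residue field $\K$. Let $\mathfrak m$ be its maximal ideal, $L$ its field of fractions, and $r\ge1$ its dimension. The field $L$ contains $F$, $\pi$ and the elements $z_j$, $a_\pm(z_j)$, $\varphi(z_j)$. Moreover $v\ge N\delta$ on $\mathfrak m^N$.

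\subsubsection{Upper bound on the transcendence degree}

We claim that
\begin{equation}\label{eq:runge}
\trdeg_\K F\le r .
\end{equation}
Let $x_1,\ldots,x_d\in F$ be algebraically independent over $\K$, and let $b\in B\setminus\{0\}$ be a common denominator for them. If $P\in\K[X_1,\ldots,X_d]$ is non-zero of degree at most $\Delta$, then $P(x_1,\ldots,x_d)$ is non-zero. It is represented by a sequence of height $O(H_\nu^{C_1\Delta})$, where $C_1$ does not depend on $P$ or $\Delta$. By \eqref{eq:liouville}, the element $b^\Delta P(x_1,\ldots,x_d)$ of $B$ has valuation at most $C_2\Delta$, with $C_2$ again independent of $P$ and $\Delta$. It is therefore not in $\mathfrak m^N$ for $N=\lfloor C_2\Delta/\delta\rfloor+1$.

Hence the space of polynomials of degree at most $\Delta$ embeds $\K$-linearly in $B/\mathfrak m^N$. The former has dimension at least $\Delta^d/d!$. The latter has dimension $O(\Delta^r)$ by the Hilbert--Samuel theorem \cite[Theorem~13.4]{mats}. Letting $\Delta\to\infty$ gives $d\le r$, which proves \eqref{eq:runge}.

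\subsubsection{Choice of a derivation}

By Cohen's theorem \cite[Theorem~29.4]{mats}, $B$ is a finite module over a subring $\K[[T_1,\ldots,T_r]]$ of formal power series. The derivations $\partial/\partial T_k$ extend uniquely to derivations $\partial_k$ of $L$. Since the module is finite, there exists $e\in B\setminus\{0\}$ such that $e\partial_k$ maps $B$ to itself. It then maps $\mathfrak m^{N+1}$ into $\mathfrak m^N$, so it is continuous. Consequently the chain rule
\begin{equation}\label{eq:chain}
\partial_k f(y_1,\ldots,y_q)=\sum_{j=1}^q\frac{\partial f}{\partial Y_j}(y_1,\ldots,y_q)\,\partial_ky_j
\end{equation}
holds for every $f\in\K[[Y_1,\ldots,Y_q]]$.

For $x\in L$ write $dx=(\partial_1x,\ldots,\partial_rx)\in L^r$. Applying \eqref{eq:chain} to $T_1,\ldots,T_r$ shows that $dy_1,\ldots,dy_q$ span $L^r$. If $dx=0$, the minimal polynomial of $x$ over the field of fractions of $\K[[T_1,\ldots,T_r]]$ has constant coefficients, so $x$ is algebraic over $\K$. As $v(z_j)\neq0$, this proves that $dz_j\ne0$ for all $j$.

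It follows that if $w_1,\ldots,w_{r-1}$ are sufficiently general $\Z$-linear combinations of $y_1,\ldots,y_q$, then $dw_1,\ldots,dw_{r-1}$ span a hyperplane of $L^r$ that contains no $dz_j$. In particular the $w_k$ are algebraically independent over $\K$. Let $D$ be a non-zero $L$-linear combination of the $\partial_k$ that kills $w_1,\ldots,w_{r-1}$. Then $D$ satisfies the chain rule, and $Dz_j\ne0$ for all $j$.

\subsubsection{Conclusion}

Let $L_1$ be the differential subfield of $(L,D)$ generated over $\K$ by the elements $w_k$, $z_j$, $a_\pm(z_j)$ and $\varphi(z_j)$. Its field of constants $C$ is countable and contains $\K(w_1,\ldots,w_{r-1})$. Let us prove that
\begin{equation}\label{eq:lower}
\trdeg_C C\big(z_1,\ldots,z_n,\varphi(z_1),\ldots,\varphi(z_n)\big)\ge n+1 .
\end{equation}
We embed $C$ in $\C$ over $\K$. As $C$ is algebraically closed in $L_1$, the ring $L_1\otimes_C\C$ is a domain. Its field of fractions has field of constants $\C$, and this extension of scalars preserves the left-hand side of \eqref{eq:lower}. Let $M$ be a Picard--Vessiot extension of this field containing non-zero elements $s_j,E_j$ such that
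$$
Ds_j=-s_j\,Dz_j/(2z_j),\qquad DE_j=\ii E_j\,Dz_j .
$$
By the chain rule, $h_j^\pm=s_jE_j^{\pm1}a_\pm(z_j)$ are independent solutions of Bessel's equation in the variable $z_j$. Let $W_j$ be the corresponding fundamental matrix, and put
$$
e_j=h_j^+/h_j^-,\qquad t_j=2\ii\varphi(z_j).
$$
The definition of $\varphi$ gives $De_j=e_jDt_j$.

After renumbering, we may assume that $t_1,\ldots,t_p$ is a basis of the $\Q$-span of $t_1,\ldots,t_n$ modulo $\C$. Then $e_1,\ldots,e_n$ are algebraic over $\C(e_1,\ldots,e_p)$. Since $z_j\det W_j$ is a non-zero constant, the entries of $W_j$ are generated over $\C(z_j,e_j)$ by $h_j^-$ and its derivative with respect to $z_j$. Proposition~\ref{prop:AS} now yields
$$
p+3n+1\le\trdeg_\C\C(z_1,\ldots,z_n,t_1,\ldots,t_n)+p+2n,
$$
which is \eqref{eq:lower}.

By \eqref{eq:exact}, the field $F(\pi,z_1,\ldots,z_n)$ contains all the $\varphi(z_j)$. It also contains all the $w_k$. Hence its transcendence degree over $\K$ is at least $(r-1)+(n+1)$ by \eqref{eq:lower}. But it is at most $r+n-1$ by \eqref{eq:assumption} and \eqref{eq:runge}. This contradiction proves Proposition~\ref{prop:main}.

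\section{Proof of Theorem~\ref{theo:1} and Corollary~\ref{coro:1}}\label{sec:3}

\begin{proof}[Proof of Theorem~\ref{theo:1}]
If the theorem fails, then for each $\nu$ there are $H_\nu\ge\nu$ and distinct $z_{1,\nu},\ldots,z_{n,\nu}\in\calZ\cap[H_\nu^\delta,H_\nu]$ that form a point at distance less than $H_\nu^{-\nu}$ from $V$. Every polynomial vanishing on $V$ takes negligible values at these points, so it vanishes at $(z_1,\ldots,z_n)\in\calR^n$. Therefore
$$
\trdeg_\Q\Q(\pi,z_1,\ldots,z_n)\le 1+t+\dim V\le n-1,
$$
which contradicts Proposition~\ref{prop:main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{coro:1}]
We may assume that $X$ has infinitely many special points. Its constant coordinates are then zeros of $J_\kappa$. Let $x_1,\ldots,x_p$ be a maximal family of non-constant coordinates, no two of which agree up to sign on $X$. Then $X$ lies in a special subvariety of dimension $p$.

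All zeros of $J_\kappa$ are real, and each of $x_1,\ldots,x_p$ takes a given value only finitely often on $X$. So these coordinates tend to infinity in modulus along the special points of $X$. Any two of them are algebraically dependent. Hence there is $\gamma>0$ such that, at all but finitely many special points, $|x_1|,\ldots,|x_p|$ are distinct elements of $\calZ$ and $\min|x_j|\ge(\max|x_j|)^\gamma$. The points $(|x_1|,\ldots,|x_p|)$ lie on a curve $Y\subset\C^p$, the union of the images of the projection of $X$ under changes of sign.

In case $(i)$ we have $p\ge t+3$, and Theorem~\ref{theo:1} applied to $Y$ gives a contradiction.

In case $(ii)$ we have $p\ge2$. Let $Y'$ be the plane curve obtained from $Y$ by keeping the first two coordinates. There is an integer $d$ such that a given number is equal to $|x_1|$ or $|x_2|$ for at most $d$ special points. Put $s=t+2$. Among $2ds$ special points of large height, we can thus choose $s$ points for which the $2s$ numbers $|x_1|,|x_2|$ are pairwise distinct. They form a point of $Y'^s\subset\C^{2s}$, and $\dim Y'^s=2s-t-2$. By Theorem~\ref{theo:1}, for any $\delta\in(0,1)$ and any $H$ large in terms of $\delta$, fewer than $2ds$ special points have their height in $[H^\delta,H]$. The number of special points of height at most $H$ is therefore at most
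$$
2ds\,\frac{\log\log H}{\log(1/\delta)}+O_\delta(1).
$$
Since $d$ and $s$ do not depend on $\delta$, this proves $(ii)$.
\end{proof}

\section{Proof of Theorem~\ref{theo:2}}\label{sec:4}

In this section $\kappa=1$ and $\tau=0$. After a dilation by $2\pi$, an orthogonal set is a planar set all of whose distances lie in $\calZ$. We write $|XY|$ for the distance between $X$ and $Y$.

Only finitely many such sets, up to isometry, have their diameter below a given bound. Moreover the diameter of a set with more than $5$ points is that of one of its subsets with $6$ points. We therefore consider a sequence of sets $\Lambda_\nu$ with $N\in\{5,6\}$ points, whose diameter tends to infinity. We must reach a contradiction when $N=6$, and also when $N=5$ under the assumption of $(ii)$. The index $\nu$ is omitted from now on.

\subsection{First reductions}\label{ssec:41}

The arguments of this subsection are elementary, in the spirit of \cite{fug2,ik}. For $z\in\calZ$ and $m=m(z)\in\Z+\frac14$, Eq.~\eqref{eq:phase} gives
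\begin{equation}\label{eq:mcmahon}
z=\pi m-\frac3{8z}+O(z^{-3}),\qquad z^2=\pi^2m^2-\frac34+O(z^{-2}).
\end{equation}
By Sturm's comparison theorem, the gaps between the zeros $j_k$ of $J_1$ exceed $\pi$. So $\pi(k+\frac14)-j_k$ decreases to $0$. Its first value is less than $0.1$, because $j_1=3.83\ldots$ It follows that $|XY|+|YZ|-|XZ|\ge\pi/4-0.2>1/2$ for any three distinct points of $\Lambda$.

Let $h$ be the distance from $X$ to the line $(YZ)$. Replacing $X$ by its projection on this line decreases $|XY|$ and $|XZ|$ by at most $h^2/|XY|$ and $h^2/|XZ|$, and it makes the three points collinear. Therefore
\begin{equation}\label{eq:height}
\dist\big(X,(YZ)\big)^2\ge\tfrac14\min(|XY|,|XZ|)>0.9 .
\end{equation}

For two sequences of distances, we write $x\prec y$ if $\log x=o(\log y)$, and $x\asymp y$ if neither $x\prec y$ nor $y\prec x$. Let $A,B$ be two points of $\Lambda$ at minimal distance, and take $A$ as the origin. Number the points $P_0=A$, $P_1=B$, $P_2,\ldots,P_{N-1}$ so that $r_j=|AP_j|$ is non-decreasing. For $P\ne A$ put $u_P=P/|AP|$, and let $u_P^\perp$ be a unit vector orthogonal to $u_P$.

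Suppose that $R=|AP|\to\infty$, and that $X\ne Y$ are points of $\Lambda$ within $R^{o(1)}$ of $A$. The direction of $(XP)$ differs from $u_P$ by at most $R^{-1+o(1)}$, so \eqref{eq:height} gives
\begin{equation}\label{eq:transverse}
|u_P^\perp\cdot(Y-X)|\ge 1/2 .
\end{equation}

\begin{lem}\label{lem:chain}
We have $|P_iP_j|\asymp r_j$ whenever $i<j$. Moreover $r_2\to\infty$.
\end{lem}

\begin{proof}
We have $|P_iP_j|\le2r_j$. Assume that $|P_iP_j|\prec r_j$. Then $r_1\prec r_j$ and $r_i\asymp r_j$, so $i\ge2$. Put $P=P_i$, $Q=P_j$ and $R=|AP|$. Choose coordinates in which $P=(R,0)$, $B=(b_1,b_2)$ and $Q=P+(q_1,q_2)$. The numbers $b_1,b_2,q_1,q_2$ are at most $R^{o(1)}$ in modulus, so
$$
|AP|-|AQ|-|BP|+|BQ|=-b_2q_2/R+O(R^{-3/2}).
$$
By \eqref{eq:mcmahon}, the left-hand side is within $O(R^{-3/2})$ of $\pi\Z$. Thus $b_2q_2\to0$, which contradicts \eqref{eq:height}.

Now assume that $r_2$ is bounded. We may then suppose that the triangle $ABP_2$ does not depend on $\nu$. Put $P=P_{N-1}$ and $R=|AP|$, so that $R\to\infty$. Let $u=\lim u_P$, and write $u_P=u\cos\theta+u^\perp\sin\theta$ with $\theta\to0$. For $X\in\{B,P_2\}$ we have
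$$
|XP|-R=-u_P\cdot X+\frac{(u_P^\perp\cdot X)^2}{2R}+O(R^{-2}).
$$
By \eqref{eq:mcmahon}, the left-hand side is a constant plus $O(R^{-2})$, and this constant must be $-u\cdot X$. Writing $\xi=u^\perp\cdot X$, we obtain
$$
\theta\xi+O(\theta^2)=\frac{\xi^2+o(1)}{2R}.
$$
Since $\xi\ne0$ by \eqref{eq:transverse}, this gives $2R\theta\to\xi$. Hence $u^\perp\cdot B=u^\perp\cdot P_2$, which contradicts \eqref{eq:transverse}.
\end{proof}

\subsection{Application of the Schanuel-type inequality}\label{ssec:42}

Fix a \emph{scale} $H=r_j$ with $j\ge2$. Let $\calR$ and $\calF$ be the associated fields, and put $k=\calF(\pi)$. A point $P$ is \emph{far} if $H\prec|AP|$, and \emph{near} otherwise. Near points define points of $\calR^2$, and by \eqref{eq:height} no three of them become collinear there. A distance $z$ between near points is \emph{long} if $z\asymp H$. A set of near points is \emph{long} if all its distances are.

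Let $Z$ be the set of values of the long distances. Proposition~\ref{prop:main} gives
\begin{equation}\label{eq:defect}
\trdeg_k k(Z')\ge\#Z'-1\qquad\text{for every }Z'\subset Z .
\end{equation}
So $Z$ has at most one minimal subset that is algebraically dependent over $k$. When it exists we denote it by $\Gamma$. In that case every dependent subset of $Z$ contains $\Gamma$, and an element of $Z$ that is algebraic over the field generated over $k$ by the other ones belongs to $\Gamma$. The ideal of relations over $k$ between the squares of the elements of $\Gamma$ is principal; let $G$ be a generator.

\begin{lem}\label{lem:far}
\begin{enumerate}
\item[$(i)$] If $P$ is far and $X$ is near, then $u_P\cdot X\in k$.
\item[$(ii)$] If $P\ne Q$ are far, then $u_P$ and $u_Q$ are linearly independent in $\calR^2$.
\item[$(iii)$] If there are two far points then $\#Z\le2$. If there are three, then $\#Z\le1$.
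\end{enumerate}
\end{lem}

\begin{proof}
Put $R=|AP|$. Comparing $|XP|$ with $|AP|$ and using \eqref{eq:mcmahon}, we find an integer $n_{P,X}$ such that
\begin{equation}\label{eq:projection}
u_P\cdot X=\pi n_{P,X}+O(H^C/R)
\end{equation}
for some $C$. The error term is negligible, which proves $(i)$.

Suppose that $u_Q=\pm u_P$ in $\calR^2$, with $|AQ|\ge R$. Then $n_{Q,X}=\pm n_{P,X}$. We apply \eqref{eq:projection} to $X=B$ and $X=P_2$. The area of $ABP_2$ is bounded below by \eqref{eq:height}, so $|u_Q\mp u_P|\le R^{-1+o(1)}$. Thus $P$ is within $R^{o(1)}$ of the line $(AQ)$. Since $|PQ|\asymp|AQ|$ by Lemma~\ref{lem:chain}, this contradicts \eqref{eq:height} and proves $(ii)$.

Let $u,u'$ be the directions of two far points, and put $c=u\cdot u'$. If $X$ is a difference of near points, then $p=u\cdot X$ and $q=u'\cdot X$ lie in $k$, and
\begin{equation}\label{eq:oblique}
|X|^2=\frac{p^2+q^2-2cpq}{1-c^2}\in k(c).
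\end{equation}
Hence $\#Z\le2$ by \eqref{eq:defect}. A third far point has a direction $\alpha u+\beta u'$, with $\alpha\beta\ne0$ by $(ii)$. Taking scalar products with $B$ and $P_2$ shows that $\alpha,\beta\in k$. The equality $\alpha^2+\beta^2+2\alpha\beta c=1$ then gives $c\in k$, so $\#Z\le1$.
\end{proof}

Let $S=\{X_1,\ldots,X_p\}$ be a long set, and let $Z(S)\subset Z$ be the set of its distances. On the hyperplane $x_1+\cdots+x_p=0$ we have
\begin{equation}\label{eq:gram}
\Big|\sum_{i=1}^p x_iX_i\Big|^2=\sum_{z\in Z(S)}z^2Q_z(x),
\qquad\text{where}\quad
Q_z(x)=-\sum_{i<j,\ |X_iX_j|=z}x_ix_j .
\end{equation}
The form $I=\sum_zQ_z=\frac12\sum_ix_i^2$ is positive definite. At the difference of the $i$-th and $j$-th basis vectors, $Q_z$ takes the value $1$ if $|X_iX_j|=z$, and $0$ otherwise.

\begin{lem}\label{lem:circuit}
Let $S$ be a long set.
\begin{enumerate}
\item[$(i)$] If $\#S=4$, then $Z(S)=\Gamma$ and $G$ is homogeneous.
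\item[$(ii)$] If $\#S=3$ and there is a far point, then $Z(S)=\Gamma$ and $G$ is not homogeneous.
\end{enumerate}
In particular, if there is a far point then no set of four points is long.
\end{lem}

\begin{proof}
$(i)$ The form $Q$ defined by \eqref{eq:gram} has rank $2$ on a space of dimension $3$. So the squares of the elements of $Z(S)$ are a zero of $\det(\sum_z\lambda_zQ_z)$. This polynomial in the $\lambda_z$ is homogeneous, and it is non-zero since $\det I\ne0$. Hence $\Gamma\subset Z(S)$ and $G$ is homogeneous.

To prove that a given $z\in Z(S)$ belongs to $\Gamma$, it is enough to show that $\det(Q+sQ_z)$ is a non-zero polynomial in $s$. Assume the contrary. We work over the subfield of $\calR$ given by real sequences, in a basis in which $Q=\operatorname{diag}(1,1,0)$ and $Q_z=(q_{ij})$. The coefficients of $s$ and $s^2$ give $q_{33}=0$ and $q_{13}^2+q_{23}^2=0$. So $Q_z$ comes from a quadratic form $g$ on the plane. This form takes the value $1$ on the edges $X_i-X_j$ of length $z$, and $0$ on the other edges.

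Both kinds of edges occur, since four points of the plane cannot be equidistant. Thus the forms $g$ and $z^2g-|\cdot|^2$ are non-zero, and each vanishes in at most two directions. It follows that the six edges have at most four directions. As no three points are collinear, $S$ is a parallelogram, with edges $a$, $b$, $a+b$, $a-b$. Moreover $g$ is equal to $1$ on exactly two of these four vectors, and to $0$ on the other two. This is incompatible with $g(a+b)+g(a-b)=2g(a)+2g(b)$.

$(ii)$ Let $u$ be the direction of a far point. Put $\ell(x)=\sum_ix_i\,u\cdot X_i$ and $\ell'(x)=\sum_ix_i\,u^\perp\cdot X_i$. The form $\ell$ has coefficients in $k$. The form $Q-\ell^2=\ell'^2$ is singular on a space of dimension $2$.

Let $z\in Z(S)$. If $\det(\ell'^2+sQ_z)$ vanishes identically, then $Q_z$ is singular and vanishes on the kernel of $\ell'$. The form $Q_z$ is singular only if exactly two sides, say $X_1X_2$ and $X_1X_3$, have length $z$, and then $Q_z=x_1^2$. It does not vanish on the kernel of $\ell'$, because $u^\perp\cdot(X_2-X_3)\ne0$ by \eqref{eq:transverse}. So every element of $Z(S)$ is algebraic over the field generated over $k$ by the other ones, and $Z(S)=\Gamma$.

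If $G$ were homogeneous, the relation $\det(Q-\ell^2)=0$ would imply $\det(sQ-\ell^2)=0$ for all $s$. This is impossible since $\det Q\ne0$.
\end{proof}

\begin{lem}\label{lem:five}
No set of five points is long.
\end{lem}

\begin{proof}
Let $S$ be such a set, and put $n=\#Z(S)\ge2$. The form \eqref{eq:gram} has rank $2$ on a space of dimension $4$. So the quartic $\Delta(\lambda)=\det(\sum_z\lambda_zQ_z)\in\Q[\lambda]$ and all its first derivatives vanish at the point $(z^2)_{z\in Z(S)}$. By \eqref{eq:defect}, the ideal of this point in $\Q[\lambda]$ is generated by one irreducible polynomial $G_0$, which we take with integer coefficients. Hence $G_0^2$ divides $\Delta$. It follows that $G_0$ is homogeneous of degree $1$ or $2$, and that $G_0(1,\ldots,1)\ne0$.

If $G_0=\sum_zc_z\lambda_z$, then \eqref{eq:mcmahon} gives
$$
\pi^2\sum_zc_z\,m(z)^2\longrightarrow\frac34\sum_zc_z\ne0 .
$$
The sum on the left lies in $\frac1{16}\Z$, so this contradicts the irrationality of $\pi^2$.

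If $G_0$ has degree $2$, then $\Delta$ is a constant multiple of $G_0^2$. For each $z$, the polynomial $\det(Q_z-sI)$ is then a constant multiple of a square. Since $Q_z$ is not proportional to $I$, it has two eigenvalues $a<b$ with respect to $I$, each of multiplicity $2$. Thus $Q_z-aI$ and $bI-Q_z$ are positive semi-definite of rank $2$, and each of them is the form attached to a configuration of five points spanning the plane.

Let $\mathcal G$ be the graph formed by the edges of $S$ of length $z$. In the first configuration, the squared distances are $1-a$ on $\mathcal G$ and $-a$ on its complement. In the second one they are $b-1$ and $b$. If $a=0$ the complement of $\mathcal G$ is disconnected, and if $b=1$ then $\mathcal G$ is disconnected. These cannot both happen. So one of the two configurations consists of five distinct points with exactly two distances. Such a set is a regular pentagon (see \cite{ef}), and $\mathcal G$ is a cycle of length $5$.

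As this holds for every $z$, we have $n=2$, and $S$ is itself a regular pentagon. Its diagonal $z_1$ and its side $z_2$ satisfy $z_1^2-z_1z_2-z_2^2=0$ and $z_1/z_2+z_2/z_1=\sqrt5$. With $m_j=m(z_j)$, Eq.~\eqref{eq:mcmahon} gives
$$
\pi^2(m_1^2-m_1m_2-m_2^2)\longrightarrow-\tfrac38\sqrt5 .
$$
The factor in parentheses lies in $\frac1{16}\Z$, so this contradicts the transcendence of $\pi$.
\end{proof}

Lemma~\ref{lem:five}, applied with $N=5$ and $H=r_4$, proves part $(ii)$ of Theorem~\ref{theo:2}.

\subsection{Conclusion}

We now take $N=6$, and write $C,D,E,F$ for $P_2,P_3,P_4,P_5$. Suppose that $r_j\asymp r_{j+2}$ for some $j\in\{1,2\}$. At the scale $r_{j+2}$, the set $\{A,P_j,P_{j+1},P_{j+2}\}$ is long by Lemma~\ref{lem:chain}. The point $P_{j+3}$ cannot be far, by Lemma~\ref{lem:circuit}, and it cannot be near, by Lemma~\ref{lem:five}. Therefore
\begin{equation}\label{eq:gaps}
r_1\prec r_3\qquad\text{and}\qquad r_2\prec r_4 .
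\end{equation}
We shall use the following consequence of \eqref{eq:height}: if $r_1\prec r_2$, then at most one of $C,D,E,F$ is equidistant from $A$ and $B$. Indeed, two such points would span a line at distance $r_1/2$ from $A$.

\subsubsection{The case $r_2\asymp r_3$}

Take $H=r_3$. By \eqref{eq:gaps} we have $r_1\prec H$, and $E,F$ are far. Exchanging $C$ and $D$ if necessary, we may assume that $|AC|\ne|BC|$. Lemma~\ref{lem:far} then shows that $Z=\{|AC|,|BC|\}$. These two numbers differ by at most $r_1$, so the triangle $ACD$ is asymptotically equilateral.

By \eqref{eq:defect} and \eqref{eq:oblique}, the number $c=u_E\cdot u_F$ is transcendental over $k$. Hence two differences of near points with the same length have the same values of $p^2+q^2$ and of $pq$ in \eqref{eq:oblique}. Up to sign, they are either equal or exchanged by the reflection $\sigma$ that swaps $u_E$ and $u_F$. Each side of $ACD$ is thus of the form $\pm X$ or $\pm\sigma X$, with $X\in\{C-A,C-B\}$. But $C-A$ and $C-B$ have the same limit direction. So the sides of $ACD$ have at most two limit directions, which is absurd.

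\subsubsection{The case $r_2\prec r_3$}

Take first $H=r_2$. The points $D,E,F$ are far, so $\#Z\le1$ by Lemma~\ref{lem:far}. If $r_1\asymp r_2$, the triangle $ABC$ is equilateral, say with side $z$. Then
$$
\tfrac34z^2=(u_D\cdot B)^2-(u_D\cdot B)(u_D\cdot C)+(u_D\cdot C)^2 .
$$
By \eqref{eq:projection}, the right-hand side is within $o(1)$ of $\pi^2\Z$. Together with \eqref{eq:mcmahon}, this contradicts the irrationality of $\pi^2$. Hence $r_1\prec r_2$ and $|AC|=|BC|$.

Let $P\in\{D,E,F\}$. Then $|AP|\ne|BP|$, since $C$ is already equidistant from $A$ and $B$. By \eqref{eq:transverse}, the component of $u_P$ normal to $(AB)$ is at least $1/(2r_1)$ in modulus. So $|u_P\cdot C|\ge r_2^{1-o(1)}$, and we obtain
\begin{equation}\label{eq:column}
0<\big||AP|-|BP|\big|\le r_1,\qquad 3r_1<\big||AP|-|CP|\big|\le r_2 .
\end{equation}
In particular $|AP|$, $|BP|$ and $|CP|$ are pairwise distinct.

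Now take $H=r_3$. The set $Z$ contains the three numbers $|AD|,|BD|,|CD|$. By Lemma~\ref{lem:far} there is at most one far point, so $E$ is near.

Suppose that $F$ is far. Lemma~\ref{lem:circuit} gives $\Gamma=\{|XD|,|XE|,|DE|\}$ for each $X\in\{A,B,C\}$. This set has three elements, so it contains some $z\ne|DE|$. For each $X$ we have $z=|XD|$ or $z=|XE|$. One of these equalities holds for two of the points $A,B,C$, which contradicts \eqref{eq:column}.

So $F$ is near, and Lemma~\ref{lem:circuit} gives $\Gamma=Z(\{X,D,E,F\})$ for each $X\in\{A,B,C\}$. Consider the $3\times3$ table of the distances $|XP|$, with rows indexed by $X\in\{A,B,C\}$ and columns by $P\in\{D,E,F\}$. Let $T$ be the set of elements of $\Gamma$ that are not the length of a side of $DEF$. An element of $T$ occurs in every row, and at most once in each column. So it occurs exactly once in each row and in each column.

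If $T$ contains two elements $z,z'$, there is a column in which $z$ lies in the row $C$, and a column in which neither $z$ nor $z'$ does. By \eqref{eq:column}, the first gives $|z-z'|>2r_1$ and the second gives $|z-z'|\le r_1$. This is impossible.

If $T$ is empty, each column consists of the three sides of $DEF$. By \eqref{eq:column}, the six distances between $A,D,E,F$ then differ by $O(r_2)=o(r_3)$. This is impossible too, since four points of the plane cannot be asymptotically equidistant.

Finally, let $T=\{z\}$. All the entries of the table are $z+O(r_2)$. By the remark just made, the three sides of $DEF$ cannot all be of this form. So the table contains at most three different values, and all its columns consist of the same three numbers. By \eqref{eq:column}, the entry in the row $C$ is the only one of them at distance more than $2r_1$ from the other two. The row $C$ is therefore constant, although $z$ occurs in it exactly once. This last contradiction completes the proof of Theorem~\ref{theo:2}.

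\begin{thebibliography}{99}

\bibitem{ax} J. Ax, On Schanuel's conjectures, \emph{Ann. of Math.} \textbf{93} (1971), 252--268.

\bibitem{bkkp} G. Binyamini, A. Kiro, G. Kozma, J. Pila, Counting Bessel zeros and applications, preprint arXiv:2610.28477, 2026.

\bibitem{ef} P. Erd\H{o}s, P. Fishburn, Maximum planar sets that determine $k$ distances, \emph{Discrete Math.} \textbf{160} (1996), 115--125.

\bibitem{fug1} B. Fuglede, Commuting self-adjoint partial differential operators and a group theoretic problem, \emph{J. Funct. Anal.} \textbf{16} (1974), 101--121.

\bibitem{fug2} B. Fuglede, Orthogonal exponentials on the ball, \emph{Expo. Math.} \textbf{19} (2001), 267--272.

\bibitem{ik} A. Iosevich, M. N. Kolountzakis, Size of orthogonal sets of exponentials for the disk, \emph{Rev. Mat. Iberoam.} \textbf{29} (2013), 739--747.

\bibitem{lr} A. H. Lightstone, A. Robinson, \emph{Nonarchimedean fields and asymptotic expansions}, North-Holland, 1975.

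\bibitem{mats} H. Matsumura, \emph{Commutative ring theory}, Cambridge University Press, 1986.

\bibitem{oai} OpenAI, Schanuel's conjecture, preprint, December 2026.

\bibitem{runge} C. Runge, Ueber ganzzahlige L\"osungen von Gleichungen zwischen zwei Ver\"anderlichen, \emph{J. reine angew. Math.} \textbf{100} (1887), 425--435.

\bibitem{siegel} C. L. Siegel, \"Uber einige Anwendungen diophantischer Approximationen, \emph{Abh. Preuss. Akad. Wiss., Phys.-Math. Kl.} (1929), no.~1.

\bibitem{watson} G. N. Watson, \emph{A treatise on the theory of Bessel functions}, 2nd ed., Cambridge University Press, 1944.

\bibitem{wilkie} A. J. Wilkie, Diophantine properties of sets definable in o-minimal structures, \emph{J. Symbolic Logic} \textbf{69} (2004), 851--861.

\bibitem{zak} D. Zakharov, Sets of orthogonal exponentials on the disk, preprint, 2024.

\end{thebibliography}

\bigskip

\noindent Keywords: zeros of Bessel functions, Runge's method, Ax--Schanuel theorem, Manin--Mumford problem, orthogonal exponentials

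\bigskip

\noindent MSC 2020: 11J91 (Primary), 11J85, 33C10, 42B10, 52C10 (Secondary)

\end{document}
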